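# On the $d$-variation of the Schramm–Loewner evolution in the capacity parametrization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\gamma$ be a chordal SLE$_\kappa$ curve parametrized by capacity, and let $d=\min(1+\kappa/8,2)$ be its dimension. We prove that the sums $\sum_k|\gamma(t_{k+1})-\gamma(t_k)|^d$ converge in $L^1(\Omega)$ to $c_\kappa\Theta_T$ along every sequence of deterministic partitions of $[0,T]$ with vanishing mesh. Here $\Theta$ is the natural parametrization if $\kappa<8$ and the area of the curve if $\kappa\ge8$. The constant $c_\kappa$ does not depend on the partitions, and it is positive if and only if $\kappa\neq8$. For $\kappa<8$, this solves a problem raised by Lawler and Sheffield. We also prove the convergence of their variant of these sums, in which the increments are replaced by derivatives of the Loewner maps.

**Key words:** Schramm–Loewner evolution, $d$-variation, natural parametrization, reverse Loewner flow.

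## 1. Introduction

The chordal Schramm–Loewner evolution SLE$_\kappa$, $\kappa>0$, is a random curve $\gamma$ from $0$ to $\infty$ in the upper half-plane. Schramm [15] introduced it to describe scaling limits of planar lattice models. The curve is continuous [14, 11] and has Hausdorff dimension $d=\min(1+\kappa/8,2)$ [14, 1]. The Loewner equation parametrizes it by capacity. The continuum analogue of the number of steps of a lattice path should instead be a $d$-dimensional length.

Lawler and Sheffield [12] discussed several candidates for this length when $\kappa<8$. One is the Minkowski content. Another is the $d$-variation, that is, the limit of
$$V_\pi=\sum_{k=0}^{n-1}|\gamma(t_{k+1})-\gamma(t_k)|^d \tag{1.1}$$
as the mesh $|\pi|$ of the partition $\pi=\{0=t_0<\dots<t_n=T\}$ tends to zero. They expected this limit to exist for a wide class of partitions and to be independent of their choice. A third candidate, which they stated for equal steps, is the limit of
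$$D_\pi=\sum_{k=0}^{n-1}\Delta_k^{d/2}\,\big|f_{t_k}'(i\sqrt{\Delta_k})\big|^d,\qquad \Delta_k=t_{k+1}-t_k, \tag{1.2}$$
where $f_t$ is the centred inverse Loewner map. They left these limits open and defined the natural parametrization $\Theta$ by a Doob–Meyer decomposition. Lawler and Zhou [13] extended the construction to all $\kappa<8$, and Lawler and Rezaei [10] identified $\Theta$ with a multiple of the Minkowski content.

Several results on the variation of SLE are known. The curve has finite $p$-variation for every $p>d$, by Werness [16] for $\kappa\le4$ and by Friz and Tran [3] for $\kappa\ne8$. Zhan [17] constructed a version of SLE which is self-similar with stationary increments in the natural parametrization. Holden and Yuan [5] found the exact gauge function for the supremum of variation sums over all partitions. Moment estimates for the terms of (1.2) are due to Lawler [9], and Kennedy [7] studied a version of (1.1) numerically. To our knowledge, the convergence of (1.1) or (1.2) has not been proved for any $\kappa>0$.

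Our method comes from the study of the fractional Brownian motion $B^H$. Essaky and Nualart [2] proved for $H<\frac12$, following Guerra and Nualart [4] for $H>\frac12$, that a divergence integral $\int u\,\delta B^H$ has $\frac1H$-variation $E|B^H_1|^{1/H}\int|u_s|^{1/H}ds$. They freeze the integrand, discard a remainder that is small in $L^{1/H}$, and apply the ergodic theorem to many small increments sharing one frozen value.

We apply this idea with $d$ in place of $1/H$. After time $s$, an increment of $\gamma$ is the integral of $f_s'$ along a curve independent of the past, so $f_s'$ plays the role of the integrand. Two changes are needed. First, $f_s'$ is singular at the point where that curve starts, so it has to be frozen many steps before the increment occurs. Second, the sum (1.1) is carried by atypical increments, so the ergodic theorem has to be used under a weighted measure. This measure, and the time change that goes with it, are taken from [9, 12].

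Our main result, Theorem 5.2, is that for $\kappa\neq8$
$$V_\pi\longrightarrow c_\kappa\Theta_T\quad\text{in }L^1(\Omega)\text{ as }|\pi|\to0,\qquad 0<c_\kappa<\infty,$$
with no restriction on the deterministic partitions. Theorem 5.1 is the corresponding statement for $D_\pi$. For $\kappa=8$, Theorem 6.1 shows that both sums tend to zero, although the curve fills space.

Section 2 recalls the Loewner flows and the natural parametrization. Section 3 gives the moment estimates. The freezing argument is carried out in Section 4. Section 5 computes the $d$-variation, and Section 6 treats $\kappa=8$.

## 2. Preliminaries on the Loewner flow

We refer to [8] for the standard facts recalled here. The letter $C$ stands for a constant that may change between occurrences and never depends on the partition.

For $z=x+iy$ in the upper half-plane $\mathbb H$, put $S(z)=y/|z|$. Let $\rho$ be the hyperbolic distance, with length element $|dz|/y$. Holomorphic self-maps of $\mathbb H$ do not increase $\rho$.

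Let $\mathcal U$ be the set of univalent functions on $\mathbb H$, with the topology of locally uniform convergence. For $f\in\mathcal U$, set $f^\circ=(f-f(i))/f'(i)$. The family $\mathcal U^\circ=\{f^\circ:f\in\mathcal U\}$ is compact. Koebe's theorems give, with a universal constant $C$,
$$\big|\log|f'(z)|-\log|f'(z')|\big|\le C\rho(z,z'),\qquad |f(z)-f(i)|\le Ce^{C\rho(z,i)}|f'(i)|, \tag{2.1}$$
and
$$\operatorname{dist}(f(z),\partial f(\mathbb H))\ge \tfrac14\,y\,|f'(z)|. \tag{2.2}$$

**The forward flow.** Let $a=2/\kappa$, and let $U$ be a standard Brownian motion with filtration $(\mathcal F_t)$. The equation
$$\partial_tg_t(z)=\frac{a}{g_t(z)-U_t},\qquad g_0(z)=z,$$
defines conformal maps $g_t:H_t\to\mathbb H$. This normalization differs from Schramm's by a linear change of time. Put $f_t(z)=g_t^{-1}(z+U_t)$. The SLE$_\kappa$ curve is $\gamma(t)=\lim_{y\downarrow0}f_t(iy)\in\partial H_t$.

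For $s\le t$ we have $f_t=f_s\circ f_{s,t}$, where $f_{s,t}$ is independent of $\mathcal F_s$ and distributed as $f_{t-s}$. For every $\ell>0$, the process $(\ell^{-1}f_{\ell^2t}(\ell\,\cdot))_{t\ge0}$ has the law of $(f_t)_{t\ge0}$. We call this property scaling.

**The reverse flow.** Let $B$ be the canonical Brownian motion, with law $P$ and filtration $(\mathcal B_t)$. Let $h_t(z)=Z_t=X_t+iY_t$ solve
$$Z_t=z-\int_0^t\frac{a}{Z_s}\,ds+B_t. \tag{2.3}$$
Each $h_t$ is a univalent self-map of $\mathbb H$, and $h_t=h_{s,t}\circ h_s$, where $h_{s,t}$ is driven by the increments of $B$ on $[s,t]$. If $t$ is fixed and $B_s=U_t-U_{t-s}$ for $s\le t$, then $h_t=f_t$. From (2.3),
$$\partial_tY_t=\frac{aY_t}{|Z_t|^2},\qquad \partial_t\log\frac{|h_t'(z)|}{Y_t}=-\frac{2aY_t^2}{|Z_t|^4},\qquad y\le Y_t\le\sqrt{y^2+2at}. \tag{2.4}$$

For $r>0$, define
$$\zeta=r-\frac{\kappa r^2}{8},\qquad \lambda=\zeta+\frac{\kappa r}{4},\qquad w(z)=y^{\zeta}S(z)^{-r}.$$
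Note that $w(i)=1$ and that $\log w$ is Lipschitz with respect to $\rho$. By Itô's formula, the process $M_t=|h_t'(z)|^\lambda w(Z_t)$ of [14, 9] satisfies
$$dM_t=rX_t|Z_t|^{-2}M_t\,dB_t .$$
Since $|X_t|/|Z_t|^2\le1/y$, it is a martingale. Let $P_z^*$ be the measure with density $M_t/w(z)$ on each $\mathcal B_t$. For bounded $\mathcal B_t$-measurable $\xi$,
$$E\big[\xi\,|h_t'(z)|^\lambda\big]=w(z)\,E_z^*\big[\xi/w(Z_t)\big]. \tag{2.5}$$
By Girsanov's theorem, there is a $P_z^*$-Brownian motion $B^*$ such that
$$dX_t=(r-a)X_t|Z_t|^{-2}dt+dB_t^*. \tag{2.6}$$

Unless stated otherwise, we take
$$r=\min(1,8/\kappa),\qquad\text{so that}\qquad\lambda=d,\quad\zeta=2-d\in[0,1).$$
We write $P^*=P_i^*$. Under this measure, introduce the clock $s(t)=\int_0^t|Z_u|^{-2}du=a^{-1}\log Y_t$, and define $J$ by $\sinh J_{s(t)}=X_t/Y_t$. Itô's formula gives
$$dJ_s=-b\tanh J_s\,ds+dW_s,\qquad J_0=0,\qquad b=2a+\tfrac12-r=\Big|\frac4\kappa-\frac12\Big|, \tag{2.7}$$
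where $W$ is a Brownian motion. Conversely, $Z$ is recovered from $J$ by
$$Z_{t(s)}=e^{as}(\sinh J_s+i),\qquad t(s)=\int_0^se^{2au}\cosh^2J_u\,du. \tag{2.8}$$
Since $J$ cannot explode, $s(t)$ and $Y_t$ tend to infinity $P^*$-almost surely. By (2.4),
$$s(t)\le\bar s(t):=(2a)^{-1}\log(1+2at).$$

**The natural parametrization.** Put $G(z)=y^{d-2}S(z)^{8/\kappa-1}$ if $\kappa<8$, and $G=1$ if $\kappa\ge8$. Define
$$G_t(z)=|g_t'(z)|^{2-d}\,G(g_t(z)-U_t)\quad\text{for }z\in H_t,\qquad G_t(z)=0\quad\text{otherwise}.$$
This nonnegative process is a local martingale as long as $z\in H_t$ [14], and hence a supermartingale. Let $O_j=(-j,j)\times(1/j,j)$ for $j\ge2$.

For $\kappa<8$ we use the following result [12, 13, 10]. There are adapted, continuous, nondecreasing processes $\Theta^j$, starting at $0$, such that
$$\Theta_t^j+\int_{O_j}G_t(z)\,dx\,dy\quad\text{is a martingale}. \tag{2.9}$$
They increase with $j$ to a continuous, strictly increasing process $\Theta$, the natural parametrization. Moreover, $\Theta_t$ is a constant multiple of the $d$-dimensional Minkowski content of $\gamma[0,t]$.

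For $\kappa\ge8$ we have $\mathbb H\setminus H_t=\mathbb H\cap\gamma[0,t]$, and the curve fills $\mathbb H$ [14, 11]. We let $\Theta_t$ and $\Theta^j_t$ be the areas of $\gamma[0,t]$ and of $\gamma[0,t]\cap O_j$. These processes are continuous because $\gamma$ is, and the process in (2.9) is constant.

The conditional expectation formula in the next lemma goes back to [12].

**Lemma 2.1.** *Let $\kappa\ne8$ and $\mu(dz)=(G(z)-EG_1(z))\,dx\,dy$. Then $\mu$ is a nonzero positive measure,*
$$\int_{\mathbb H}(1+|z|)^\zeta S(z)^{-r}\mu(dz)<\infty, \tag{2.10}$$
*and, for $t\ge0$ and $\Delta>0$,*
$$E[\Theta_{t+\Delta}-\Theta_t\mid\mathcal F_t]=\Delta^{d/2}\int_{\mathbb H}|f_t'(\sqrt\Delta\,z)|^d\mu(dz). \tag{2.11}$$
*In particular, $0<E\Theta_T<\infty$ for $T>0$.*

*Proof.* The supermartingale property gives $0\le G-EG_1\le G$. Let $|z|^2>8a$, and let $\tau$ be the minimum of $1$ and the first time at which $|U_t|=|z|/4$. On $[0,\tau]$, the Loewner equation gives $|g_t(z)-z|\le2a/|z|$ and $|z|/2\le|g_t(z)-U_t|\le3|z|/2$. It also shows that $\log|g_t'(z)|$ and $\log(\operatorname{Im}g_t(z)/y)$ are bounded by $4a/|z|^2$ in absolute value. Hence $G_t(z)\le CG(z)$ on $[0,\tau]$, and optional stopping yields
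$$G(z)=EG_\tau(z)\le EG_1(z)+CG(z)P(\tau<1).$$
Therefore $\mu(dz)\le Ce^{-|z|^2/32}G(z)\,dx\,dy$ on all of $\mathbb H$.

We have $G(z)S(z)^{-r}=|z|^{d-2}S(z)^\nu$, where $\nu=\frac\kappa8+\frac8\kappa-3$ if $\kappa<8$ and $\nu=-\frac8\kappa$ if $\kappa>8$. In both cases $\nu>-1$, so (2.10) follows in polar coordinates.

By (2.9), the Markov property and the substitution $z=f_t(v)$,
$$E[\Theta^j_{t+\Delta}-\Theta^j_t\mid\mathcal F_t]=\int_{f_t^{-1}(O_j)}|f_t'(v)|^d\,\big(G(v)-EG_\Delta(v)\big)\,d(\operatorname{Re}v)\,d(\operatorname{Im}v).$$
Letting $j\to\infty$ and using scaling, we get (2.11). Thus $E\Theta_T=T^{d/2}\mu(\mathbb H)$, and $\mu\neq0$ because $\Theta$ is not identically zero. $\square$

## 3. $L^p$-estimates for the derivative of the Loewner flow

Estimates of the following kind, mainly on the imaginary axis, appear in [9, 6]. We need a version whose dependence on $S(z)$ is compatible with (2.10).

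**Lemma 3.1.** *Let $r>0$ be arbitrary, and let $\zeta,\lambda,w,P_z^*$ correspond to $r$. If $0<\zeta<1$, then for all $t>0$ and $z\in\mathbb H$,*
$$\big\|1/w(Z_t)\big\|_{L^{1/\zeta}(P_z^*)}\le C\,S(z)^{-\zeta}\,t^{-\zeta/2}. \tag{3.1}$$
*If $\zeta\le0$, then $1/w(Z_t)\le(y^2+2at)^{-\zeta/2}$. In particular, (3.1) also holds for $\zeta=0$, with the $L^\infty$ norm.*

*Proof.* The assertion for $\zeta\le0$ follows from $1/w(Z_t)\le Y_t^{-\zeta}$ and (2.4).

Let $0<\zeta<1$ and $\alpha=\min(1,r/\zeta-1)>0$. Then $w(Z_u)^{-1/\zeta}\le Y_u^\alpha|Z_u|^{-1-\alpha}$, which is at most $t^{-1/2}$ when $|Z_u|>\sqrt t$. When $|Z_u|\le\sqrt t$, we use $du=|Z_u|^2\,dY_u/(aY_u)$. This gives the pathwise bound
$$\int_0^tw(Z_u)^{-1/\zeta}du\le\sqrt t+\frac{t^{(1-\alpha)/2}}{a}\int_0^{\sqrt t}Y^{\alpha-1}dY=C\sqrt t. \tag{3.2}$$

Now put
$$v(t,z)=E_z^*\big[w(Z_t)^{-1/\zeta}\big]=w(z)^{-1}E\big[|h_t'(z)|^\lambda w(h_t(z))^{1-1/\zeta}\big].$$
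By (2.1) and the Lipschitz property of $\log w$, we have $v(t,z)\le Cv(t,z')$ whenever $\rho(z,z')\le1$. By scaling, $v(t,z/\ell)=\ell\,v(\ell^2t,z)$.

If $1\le\ell^2\le1+S(z)$, then $|z-z/\ell|\le y/2$, so $\rho(z,z/\ell)\le1$. Consequently $v(t,z)\le Cv(u,z)$ for all $u\in[t,(1+S(z))t]$. Averaging over this interval and applying (3.2),
$$v(t,z)\le\frac{C}{S(z)\,t}\int_0^{2t}v(u,z)\,du\le\frac{C}{S(z)\sqrt t}.$$
This is (3.1). $\square$

We return to $r=\min(1,8/\kappa)$.

**Proposition 3.1.** *Let $\kappa>0$, $t\ge0$, $z\in\mathbb H$ and $0<\varepsilon\le1$. With constants independent of $t,z,\varepsilon$,*
$$E|f_t'(z)|^d\le C\,S(z)^{-r}(1+|z|)^\zeta(1+t)^{-\zeta/2}, \tag{3.3}$$
$$E|\gamma(t)-f_t(i\varepsilon)|^d\le C\varepsilon^d(1+t)^{-\zeta/2}. \tag{3.4}$$
*There is a constant $C_\varepsilon$ such that, for every $f\in\mathcal U$,*
$$\big|f(f_{t,t+1}(i\varepsilon))-f(i\varepsilon)\big|\le C_\varepsilon\,e^{C|U_{t+1}-U_t|}\,|f'(i)|. \tag{3.5}$$
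*Finally, if $\kappa\neq8$, there exist $q\in(1,2]$ and $\theta>0$ such that*
$$E|f_t'(i)|^{qd}\le C\,t^{qd/2-1-\theta}\qquad\text{for }t\ge1. \tag{3.6}$$

*Proof.* We combine (2.5), Lemma 3.1 and the bound $1/w(Z_t)\le y^{-\zeta}$. For $t>0$ this gives
$$E|f_t'(z)|^d\le CS(z)^{-r}\min\big(1,|z|^\zeta t^{-\zeta/2}\big),$$
and (3.3) follows. Estimate (3.4) is a consequence of (3.3), Minkowski's inequality and
$$|\gamma(t)-f_t(i\varepsilon)|\le\int_0^\varepsilon|f_t'(iy)|\,dy.$$

By (2.3) and (2.4), the point $v=f_{t,t+1}(i\varepsilon)$ satisfies $\varepsilon\le\operatorname{Im}v\le\sqrt{1+2a}$ and $|\operatorname{Re}v|\le a/\varepsilon+|U_{t+1}-U_t|$. Thus $\rho(v,i)\le C_\varepsilon+|U_{t+1}-U_t|$, and (2.1) gives (3.5).

At $r=\min(1,8/\kappa)$ we have $\lambda=d$, $\lambda+\zeta=2$, and
$$\partial_r\lambda=1+\frac{\kappa(1-r)}4>0,\qquad\partial_r(\lambda+\zeta)=2+\frac\kappa4-\frac{\kappa r}2=\Big|2-\frac\kappa4\Big|.$$
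If $\kappa\neq8$, a slightly larger value $r'$ therefore has exponents $\lambda'=qd$ and $\zeta'<1$, with $q\in(1,2]$ and $\lambda'+\zeta'=2+2\theta$ for some $\theta>0$. Formula (2.5) and Lemma 3.1, applied with $r'$, give $E|f_t'(i)|^{\lambda'}\le Ct^{-\zeta'/2}$ for $t\ge1$. This is (3.6). $\square$

## 4. Freezing the derivative

Throughout this section, $\kappa\neq8$.

**Definition 4.1.** A continuous function $\Phi:\mathcal U\to\mathbb R$ is *admissible* if $\Phi(\alpha f+\beta)=|\alpha|^d\Phi(f)$ for all complex numbers $\alpha\ne0$ and $\beta$.

An admissible function satisfies $\Phi(f)=|f'(i)|^d\Phi(f^\circ)$, and it is bounded and uniformly continuous on $\mathcal U^\circ$. The basic examples are $\Phi_z(f)=|f'(z)|^d$, $z\in\mathbb H$.

For a univalent map $h:\mathbb H\to\mathbb H$, put $\delta(h)=|h'(i)|/\operatorname{Im}h(i)\le1$. The next lemma says that, if $\delta(h)$ is small, the derivative of any outer map $g$ can be frozen at $h(i)$. That is, $\Phi(g\circ h)$ can be replaced by $|g'(h(i))|^d\Phi(h)$.

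**Lemma 4.1.** *Let $\Phi$ be admissible. There is a bounded nondecreasing function $\omega$, with $\omega(0+)=0$, such that for all $g\in\mathcal U$ and all univalent $h:\mathbb H\to\mathbb H$,*
$$\big|\Phi((g\circ h)^\circ)-\Phi(h^\circ)\big|\le\omega(\delta(h)).$$

*Proof.* Write $h(i)=x_0+iy_0$ and $\alpha=h'(i)/y_0$, so that $|\alpha|=\delta(h)$. Let $\tilde g\in\mathcal U^\circ$ be the normalization of $z\mapsto g(x_0+y_0z)$. Then
$$(g\circ h)^\circ=\alpha^{-1}\tilde g(i+\alpha h^\circ).$$
By compactness of $\mathcal U^\circ$, we have $|\tilde g(i+u)-u|\le C|u|^2$ for $|u|\le\frac12$, and $h^\circ$ is bounded on each compact set uniformly in $h$. Hence $(g\circ h)^\circ-h^\circ\to0$ locally uniformly as $\delta(h)\to0$, uniformly in $g$ and $h$. The claim follows from the uniform continuity of $\Phi$ on $\mathcal U^\circ$. $\square$

From now on, $Z_t=h_t(i)$ and $\delta_t=\delta(h_t)$.

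**Lemma 4.2.** *We have $\delta_t\to0$ $P^*$-almost surely. For every admissible $\Phi$, the limit*
$$c(\Phi)=\lim_{t\to\infty}E^*\Phi(h_t^\circ)$$
*exists and is linear in $\Phi$. Moreover, $c(\Phi_z)=w(z)$.*

*Proof.* By (2.4) and (2.8),
$$\delta_t=\exp\Big(-2a\int_0^{s(t)}(\cosh J_u)^{-2}du\Big).$$
Since $b>0$, the diffusion (2.7) is positive recurrent, with invariant density proportional to $(\cosh x)^{-2b}$. The ergodic theorem shows that the integral diverges, so $\delta_t\to0$.

As $h_t=h_{m,t}\circ h_m$, Lemma 4.1 gives
$$|\Phi(h_t^\circ)-\Phi(h_m^\circ)|\le\omega(\delta_m)\qquad\text{for }t\ge m. \tag{4.1}$$
Thus $c(\Phi)$ exists, and
$$|E^*\Phi(h_m^\circ)-c(\Phi)|\le E^*\omega(\delta_m). \tag{4.2}$$

Finally, the martingale property and (2.5) give
$$w(z)=E\big[|h_t'(z)|^dw(h_t(z))\big]=E^*\Big[\Phi_z(h_t^\circ)\,\frac{w(h_t(z))}{w(h_t(i))}\Big].$$
The quotient is bounded, because $\rho(h_t(z),h_t(i))\le\rho(z,i)$. It tends to $1$, because $|h_t(z)-h_t(i)|\le C_z\delta_tY_t$ by (2.1). Therefore $c(\Phi_z)=w(z)$. $\square$

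**Lemma 4.3.** *Fix $m>0$. One can construct two processes $Z$ and $Z'$, each with the law of $Z$ under $P^*$, such that $Z'$ is independent of $(Z_t)_{t\le m}$ and $\rho(Z_L,Z_L')\to0$ in probability as $L\to\infty$.*

*Proof.* Take two independent solutions $J^1$ and $J'$ of (2.7), and let $s^*$ be their first meeting time after $\bar s(m)$. The drift of $J^1-J'$ has the sign opposite to that of $J^1-J'$. Comparison with a Brownian motion therefore shows that $s^*<\infty$ almost surely.

Let $J$ equal $J^1$ before $s^*$ and $J'$ afterwards. Then $J$ also solves (2.7). Define $Z$ and $Z'$ from $J$ and $J'$ by (2.8). Since $(Z_t)_{t\le m}$ depends only on $(J^1_s)_{s\le\bar s(m)}$, it is independent of $Z'$.

After $s^*$, the two clocks in (2.8) differ by a finite random constant $\sigma$. Hence $Z'_L=Z_{L+\sigma}$ for all large $L$. By (2.4) and (2.6), the drift of $Z$ is bounded. So, for each fixed $K$, the variables $\sup_{|u|\le K}|Z_{L+u}-Z_L|$, $L\ge K$, are tight. As $Y_{L-K}\to\infty$, it follows that $\sup_{|u|\le K}\rho(Z_{L+u},Z_L)\to0$ in probability. We conclude by choosing $K$ so that $P(|\sigma|>K)$ is small. $\square$

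The main result of this section is the following.

**Theorem 4.1.** *Let $\Phi$ be admissible, with $c(\Phi)=0$. Then*
$$\chi(L):=\sup_{t\ge L}\;t^{\zeta/2}\,E\big|E[\Phi(f_t)\mid\mathcal F_{t-L}]\big|\longrightarrow0\qquad\text{as }L\to\infty.$$

*Proof.* Fix $0<m\le L\le t$ and let $p=1/(1-\zeta)$, the exponent conjugate to $1/\zeta$. Let $\eta$ be the sign of $E[\Phi(f_t)\mid\mathcal F_{t-L}]$. Reverse time by $B_s=U_t-U_{t-s}$. Then $f_t=h_t$, and $\eta$ is a function of the increments of $B$ on $[L,t]$.

Put $\varphi=\Phi(h_m^\circ)-E^*\Phi(h_m^\circ)$. This variable is bounded uniformly in $m$. It is a function of $(Z_u)_{u\le m}$, because (2.3) recovers $B$ from $Z$. We have
$$E\big|E[\Phi(f_t)\mid\mathcal F_{t-L}]\big|=E\big[\eta\,(\Phi(h_t^\circ)-\varphi)\,|h_t'(i)|^d\big]+E\big[\eta\,\varphi\,|h_t'(i)|^d\big]=:R_1+R_2.$$

*Step 1: the freezing error.* By (4.1) and (4.2),
$$|\Phi(h_t^\circ)-\varphi|\le\omega(\delta_m)+E^*\omega(\delta_m).$$
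Formula (2.5), Hölder's inequality and Lemma 3.1 then give
$$|R_1|\le C\,t^{-\zeta/2}\,\|\omega(\delta_m)\|_{L^p(P^*)}. \tag{4.3}$$

*Step 2: the frozen term.* Define the deterministic functions
$$\psi(z)=\frac{E[\eta\,|h_{L,t}'(z)|^d]}{w(z)},\qquad\Psi(z)=\frac{E|h_{L,t}'(z)|^d}{w(z)}.$$
We have $h_t'(i)=h_{L,t}'(Z_L)h_L'(i)$, and $(\eta,h_{L,t})$ is independent of $\mathcal B_L$ under $P$. Therefore
$$R_2=E^*[\varphi\,\psi(Z_L)],\qquad\Psi(Z_L)=E^*[1/w(Z_t)\mid\mathcal B_L].$$
The second identity and Lemma 3.1 show that $\|\Psi(Z_L)\|_{L^{1/\zeta}(P^*)}\le Ct^{-\zeta/2}$.

We also have
$$|\psi(z)-\psi(z')|\le C\,\big(1\wedge\rho(z,z')\big)\big(\Psi(z)+\Psi(z')\big).$$
For $\rho(z,z')\le1$, this follows from (2.1) and the Lipschitz property of $\log w$. Otherwise it follows from $|\psi|\le\Psi$.

Now use the coupling of Lemma 4.3. Since $\varphi$ is centred and independent of $Z'$,
$$|R_2|=\big|E[\varphi\,(\psi(Z_L)-\psi(Z_L'))]\big|\le C\,t^{-\zeta/2}\,\big\|1\wedge\rho(Z_L,Z_L')\big\|_{L^p}. \tag{4.4}$$

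*Step 3: conclusion.* The norms in (4.3) and (4.4) do not depend on $t$, and the constants do not depend on $m,L,t$. By Lemma 4.3,
$$\limsup_{L\to\infty}\chi(L)\le C\|\omega(\delta_m)\|_{L^p(P^*)}.$$
The right-hand side tends to zero as $m\to\infty$, by Lemma 4.2. $\square$

## 5. The $d$-variation of SLE

We still assume $\kappa\ne8$. Fix $T>0$. For a deterministic partition $\pi$ of $[0,T]$, put
$$F_k(z)=f_{t_k}(\sqrt{\Delta_k}\,z),\qquad\text{so that}\qquad D_\pi=\sum_k|F_k'(i)|^d.$$
By scaling, $F_k$ has the law of $\sqrt{\Delta_k}\,f_{t_k/\Delta_k}$. Since $d+\zeta=2$, estimate (3.3) becomes
$$E|F_k'(z)|^d\le C\,S(z)^{-r}(1+|z|)^\zeta\,\Delta_k\,t_{k+1}^{-\zeta/2}. \tag{5.1}$$
Comparison with an integral gives, for $\tau>0$,
$$\sum_{k:\,t_k<\tau}\Delta_k\,t_{k+1}^{-\zeta/2}\le\frac2d\,(\tau+|\pi|)^{d/2}. \tag{5.2}$$
In particular, $ED_\pi\le C$.

The next lemma allows us to condition each term on a past that ends $L$ of its own step lengths earlier. It is what makes arbitrary partitions possible.

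**Lemma 5.1.** *Let $L\ge1$ be an integer, $q\in(1,2]$ and $\theta>0$. Let $I$ be a set of indices $k$ with $t_k\ge L\Delta_k$. For $k\in I$, suppose that $\xi_k$ is $\mathcal F_{t_{k+1}}$-measurable and that $E|\xi_k|^q\le C_0\Delta_k^{1+\theta}$. Then*
$$\Big\|\sum_{k\in I}\big(\xi_k-E[\xi_k\mid\mathcal F_{t_k-L\Delta_k}]\big)\Big\|_{L^q}\le C|\pi|^{\theta/q},$$
*where $C$ depends only on $C_0,L,q,\theta,T$.*

*Proof.* For $j\in\mathbb Z$, let $I_j=\{k\in I:2^{-j-1}<\Delta_k\le2^{-j}\}$. List $I_j$ in increasing order, and split it into $2L+1$ classes according to position in the list modulo $2L+1$.

If $k<k'$ lie in the same class, at least $2L$ intervals of length greater than $2^{-j-1}$ separate $t_{k+1}$ from $t_{k'}$. Hence $t_{k+1}\le t_{k'}-L\Delta_{k'}$. The summands in one class are therefore martingale differences. By Burkholder's inequality and $q\le2$, the $q$-th moment of their sum is at most
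$$C\sum_{k\in I_j}E|\xi_k|^q\le C\,2^{-j\theta}.$$
Add the $L^q$ norms over the classes and over all $j$ with $2^{-j}<2|\pi|$. $\square$

**Proposition 5.1.** *Let $\Phi$ be admissible. For each $\pi$, let $\xi_k$ be $\mathcal F_{t_{k+1}}$-measurable variables such that*
$$E[\xi_k\mid\mathcal F_{t_k}]=\Phi(F_k),\qquad E[\xi_k^2\mid\mathcal F_{t_k}]\le C_0|F_k'(i)|^{2d},$$
*where $C_0$ does not depend on $k$ or $\pi$. Then*
$$E\Big|\sum_k\xi_k-c(\Phi)D_\pi\Big|\longrightarrow0\qquad\text{as }|\pi|\to0.$$

*Proof.* Replace $\xi_k$ by $\xi_k-c(\Phi)|F_k'(i)|^d$ and $\Phi$ by $\Phi-c(\Phi)\Phi_i$. Since $c(\Phi_i)=1$, this reduces the proof to the case $c(\Phi)=0$.

Fix $\tau\in(0,T)$ and an integer $L\ge1$, and suppose that $L|\pi|\le\tau$. By (5.1) and (5.2),
$$\sum_{t_k<\tau}E|\xi_k|\le C\tau^{d/2}.$$
For $t_k\ge\tau$, the conditional Jensen inequality, scaling and (3.6) give
$$E|\xi_k|^q\le C\,E|F_k'(i)|^{qd}\le C\,t_k^{qd/2-1-\theta}\Delta_k^{1+\theta}\le C_\tau\Delta_k^{1+\theta}.$$
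So Lemma 5.1 applies to these indices. For the same indices, scaling and Theorem 4.1 give
$$E\big|E[\xi_k\mid\mathcal F_{t_k-L\Delta_k}]\big|\le\chi(L)\,\Delta_k^{d/2}(t_k/\Delta_k)^{-\zeta/2}\le2\chi(L)\,\Delta_k\,t_{k+1}^{-\zeta/2}.$$
Using (5.2) once more, we obtain
$$\limsup_{|\pi|\to0}E\Big|\sum_k\xi_k\Big|\le C\big(\tau^{d/2}+\chi(L)\big),$$
with $C$ independent of $\tau$ and $L$. Let $L\to\infty$ and $\tau\to0$. $\square$

We first apply this proposition to the increments of $\Theta$. Put $A_\kappa=\int_{\mathbb H}w\,d\mu$. By Lemma 2.1, $0<A_\kappa<\infty$.

**Theorem 5.1.** *Let $\kappa\neq8$. As the mesh of the deterministic partition $\pi$ of $[0,T]$ tends to zero,*
$$\sum_{k}\Delta_k^{d/2}\big|f_{t_k}'(i\sqrt{\Delta_k})\big|^d\longrightarrow A_\kappa^{-1}\Theta_T\qquad\text{in }L^1(\Omega).$$

*Proof. Step 1.* By (2.11),
$$Q_\pi:=\sum_kE[\Theta_{t_{k+1}}-\Theta_{t_k}\mid\mathcal F_{t_k}]=\sum_k\int_{\mathbb H}|F_k'(z)|^d\mu(dz).$$
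We claim that $Q_\pi\to\Theta_T$ in $L^1$. For $N>0$, write $\Theta=(\Theta\wedge N)+(\Theta-N)^+$. The second process contributes at most $2E(\Theta_T-N)^+$ to $E|Q_\pi-\Theta_T|$.

The first process contributes a sum of martingale differences. Its second moment is at most
$$N\,E\max_k\big(\Theta_{t_{k+1}}\wedge N-\Theta_{t_k}\wedge N\big),$$
which tends to zero by continuity and dominated convergence. Letting $N\to\infty$ proves the claim.

*Step 2.* For a compact set $K\subset\mathbb H$, the function $\Phi^K(f)=\int_K|f'|^d\,d\mu$ is admissible. By Lemma 4.2 and bounded convergence, $c(\Phi^K)=\int_Kw\,d\mu$. Proposition 5.1 with $\xi_k=\Phi^K(F_k)$ gives
$$E\Big|\sum_k\Phi^K(F_k)-D_\pi\int_Kw\,d\mu\Big|\longrightarrow0.$$
We now use (5.1), (5.2), the bound $ED_\pi\le C$ and the inequality $w(z)\le(1+|z|)^\zeta S(z)^{-r}$. They yield
$$\limsup_{|\pi|\to0}E|Q_\pi-A_\kappa D_\pi|\le C\int_{\mathbb H\setminus K}(1+|z|)^\zeta S(z)^{-r}\mu(dz).$$
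By (2.10), the right-hand side tends to zero as $K$ increases to $\mathbb H$. $\square$

We can now prove the main result.

**Theorem 5.2.** *Let $\kappa\neq8$. There is a constant $c_\kappa\in(0,\infty)$, depending only on $\kappa$, such that for every $T>0$*
$$\sum_k|\gamma(t_{k+1})-\gamma(t_k)|^d\longrightarrow c_\kappa\Theta_T\qquad\text{in }L^1(\Omega)$$
*as the mesh of the deterministic partition $\pi$ of $[0,T]$ tends to zero.*

*Proof.* For $0<\varepsilon\le1$, set
$$I_k=|\gamma(t_{k+1})-\gamma(t_k)|,\qquad I_k^\varepsilon=\big|f_{t_{k+1}}(i\varepsilon\sqrt{\Delta_k})-f_{t_k}(i\varepsilon\sqrt{\Delta_k})\big|.$$

*Step 1: removal of the remainder.* For a family $\xi=(\xi_k)$, write $\|\xi\|=(E\sum_k|\xi_k|^d)^{1/d}$. By scaling, (3.4) and (5.2),
$$\|I-I^\varepsilon\|\le C\varepsilon.$$
By scaling, (3.5), the independence of the increments of $U$, (5.1) and (5.2), we have $\|I^1\|\le C$. Hence $\|I\|$ and $\|I^\varepsilon\|$ are bounded uniformly in $\pi$ and $\varepsilon$. As in [2], the mean value theorem and Hölder's inequality give
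$$E\sum_k\big|I_k^d-(I_k^\varepsilon)^d\big|\le d\,\|I-I^\varepsilon\|\,\big(\|I\|+\|I^\varepsilon\|\big)^{d-1}\le C\varepsilon. \tag{5.3}$$

*Step 2: convergence for fixed $\varepsilon$.* Define
$$\Phi^\varepsilon(f)=E\big|f(f_1(i\varepsilon))-f(i\varepsilon)\big|^d,\qquad f\in\mathcal U.$$
By (3.5) and dominated convergence, $\Phi^\varepsilon$ is admissible. The identity $f_{t_{k+1}}=f_{t_k}\circ f_{t_k,t_{k+1}}$, scaling and (3.5) show that $\xi_k=(I_k^\varepsilon)^d$ satisfies
$$E[\xi_k\mid\mathcal F_{t_k}]=\Phi^\varepsilon(F_k),\qquad E[\xi_k^2\mid\mathcal F_{t_k}]\le C_\varepsilon|F_k'(i)|^{2d}.$$
Proposition 5.1 and Theorem 5.1 imply that
$$\sum_k(I_k^\varepsilon)^d\longrightarrow A_\kappa^{-1}c(\Phi^\varepsilon)\,\Theta_T\qquad\text{in }L^1.$$

*Step 3: passage to the limit.* Together with (5.3), this gives
$$\limsup_{|\pi|\to0}E\big|V_\pi-A_\kappa^{-1}c(\Phi^\varepsilon)\Theta_T\big|\le C\varepsilon.$$
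Since $E\Theta_T>0$, it follows that $|c(\Phi^\varepsilon)-c(\Phi^{\varepsilon'})|\le C(\varepsilon+\varepsilon')$. Hence the finite limit
$$c_\kappa=A_\kappa^{-1}\lim_{\varepsilon\to0}c(\Phi^\varepsilon)$$
exists, and $V_\pi\to c_\kappa\Theta_T$ in $L^1$. This formula involves neither $T$ nor the partitions.

*Step 4: positivity.* The curve is continuous and is not contained in $\mathbb R$, so $P(\gamma(t)\in\mathbb H)>0$ for some rational $t>0$. By scaling, there is a compact set $K\subset\mathbb H$ with $P(\gamma(1)\in K)>0$.

The variable
$$v_k=\Delta_k^{-1/2}\lim_{y\downarrow0}f_{t_k,t_{k+1}}(iy)$$
is independent of $\mathcal F_{t_k}$ and distributed as $\gamma(1)$. On $\{v_k\in K\}$ we have $\gamma(t_{k+1})=F_k(v_k)$, while $\gamma(t_k)\in\partial F_k(\mathbb H)$. By (2.2) and (2.1), there is a constant $c'>0$ such that $I_k\ge c'|F_k'(i)|$ on this event. Therefore
$$EV_\pi\ge(c')^dP(\gamma(1)\in K)\,ED_\pi.$$
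Letting $|\pi|\to0$ and using Theorem 5.1, we get $c_\kappa>0$. $\square$

The theorem carries over to conformal images, for instance to SLE in the disc. The limit has the same form as the one in [2].

**Corollary 5.1.** *Let $\kappa\neq8$, and let $\phi$ be holomorphic in a neighbourhood of $\mathbb H\cup\mathbb R$. As $|\pi|\to0$,*
$$\sum_k\big|\phi(\gamma(t_{k+1}))-\phi(\gamma(t_k))\big|^d\longrightarrow c_\kappa\int_0^T|\phi'(\gamma(t))|^d\,d\Theta_t\qquad\text{in probability}.$$

*Proof.* Let $\nu_\pi$ be the measure with mass $I_k^d$ at $t_k$. For $t\in(0,T]$, the quantity $\nu_\pi[0,t]$ differs from the variation along $(\pi\cap[0,t])\cup\{t\}$ by at most two terms. These terms vanish in the limit by continuity of $\gamma$. Theorem 5.2 thus gives $\nu_\pi[0,t]\to c_\kappa\Theta_t$ in probability.

Every sequence of partitions with vanishing mesh therefore has a subsequence along which $\nu_\pi\to c_\kappa\,d\Theta$ weakly, almost surely. To conclude, note that, uniformly in $k$,
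$$\big|\phi(\gamma(t_{k+1}))-\phi(\gamma(t_k))\big|^d=\big(|\phi'(\gamma(t_k))|^d+o(1)\big)I_k^d.\qquad\square$$

## 6. The critical case $\kappa=8$

For $\kappa=8$ we have $d=2$, $r=1$, $\zeta=0$ and $b=0$. The diffusion $J$ is then a Brownian motion, and its null recurrence makes the variation vanish.

**Theorem 6.1.** *Let $\kappa=8$. As the mesh of the deterministic partition $\pi$ of $[0,T]$ tends to zero, both $V_\pi$ and $D_\pi$ tend to $0$ in $L^1(\Omega)$.*

*Proof.* By (2.5),
$$u(t):=E|f_t'(i)|^2=E^*S(Z_t)\le1.$$
We first show that $u(t)\to0$. By (2.8), $S(Z_{t(s)})=1/\cosh J_s$. For $\eta\in(0,1)$, we separate the times at which $S(Z)<\eta$ from the others and change the clock. This gives
$$\int_0^tu(v)\,dv\le\eta t+\eta^{-2}\int_0^{\bar s(t)}e^{2as}\,P^*(\cosh J_s\le1/\eta)\,ds.$$
The probability tends to zero as $s\to\infty$, and $e^{2a\bar s(t)}=1+2at$. So the last term is $o(t)$. Since $\eta$ is arbitrary, $\int_0^tu(v)\,dv=o(t)$.

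By scaling, $E|f_t'(iy)|^2=u(t/y^2)$. Together with (2.1), this gives $u(t)\le Cu(v)$ for $v\in[t,2t]$. Averaging over $v$ shows that $u(t)\to0$.

Next, put $\bar u(t)=E|\gamma(t+1)-\gamma(t)|^2$. Insert the points $f_t(i)$ and $f_{t+1}(i)$, and use Minkowski's inequality and (3.5). We obtain
$$\bar u(t)^{1/2}\le\int_0^1\Big(u(t/y^2)^{1/2}+u((t+1)/y^2)^{1/2}\Big)dy+Cu(t)^{1/2}.$$
Hence $\bar u$ is also bounded and tends to zero at infinity. By scaling,
$$EV_\pi=\sum_k\Delta_k\,\bar u(t_k/\Delta_k),\qquad ED_\pi=\sum_k\Delta_k\,u(t_k/\Delta_k).$$
For $\tau>0$, the terms with $t_k<\tau$ contribute at most $C(\tau+|\pi|)$ to either sum. For the remaining terms, $t_k/\Delta_k\ge\tau/|\pi|\to\infty$. Letting $|\pi|\to0$ and then $\tau\to0$ finishes the proof. $\square$

**Remark 6.1.** Theorems 5.2 and 6.1 determine the $d$-variation of SLE$_\kappa$ along deterministic capacity partitions for every $\kappa>0$. They do not cover partitions that depend on the curve, such as the successive exit times from small discs used in [7].
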